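\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\oK}{\overline{K}}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\Kis}{K_{\infty}^{\mathrm{sep}}}
\newcommand{\pd}{\partial}
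\newcommand{\tpi}{\widetilde{\pi}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Epstein zeta values over function fields]{On the transcendence of Epstein zeta values over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11J93; Secondary 11G09, 11M38, 11E45}
\keywords{Epstein zeta values, Drinfeld modules, hyperderivatives, transcendence}

\begin{abstract}
Let $F$ be a form of degree $e$ over a global function field with no non-trivial zero at a fixed place. Suppose that $F$ has $e^2$ variables, the largest number possible. We prove that the sum of $F(x)^{-n}$ over the non-zero integral vectors $x$ is zero or transcendental for every $n\geq 1$, that it is transcendental for almost all $n$ divisible by the number of units, and that the algebraic relations among such sums are graded by the weight. This covers every definite quaternary quadratic form. We deduce these results from a theorem on Eisenstein series of Drinfeld modules twisted by arbitrary polynomial functions on the period lattice. The latter series take uncountably many values, so in general they are not periods of $t$-motives over a global field.
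\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field $\FF_q$ of characteristic $p$ and an indeterminate $\theta$. We write $A:=\FF_q[\theta]$, $K:=\FF_q(\theta)$ and $K_\infty:=\FF_q((1/\theta))$, and $A_+$ denotes the set of monic polynomials. All our numbers lie in $\CC_\infty$, the completed algebraic closure of $K_\infty$. This field contains the algebraic closure $\oK$ of $K$ and the separable closures $\Ks$ and $\Kis$ of $K$ and $K_\infty$.

A \emph{Drinfeld module $\phi$ of rank $r\geq 1$ over $\Ks$} is determined by an additive polynomial
\begin{equation}\label{E:phi}
\phi_t(X)=\theta X+a_1X^q+\dots+a_rX^{q^r}\in \Ks[X],\qquad a_r\neq 0,
\end{equation}
whose $m$-th iterate we denote by $\phi_{t^m}$. By Drinfeld \cite{Dri74}, there is a unique entire $\FF_q$-linear series $\Exp_\phi(z)=z+\cdots$ with $\Exp_\phi(\theta z)=\phi_t(\Exp_\phi(z))$. Its coefficients lie in $K(a_1,\dots,a_r)$. Its kernel $\Lambda_\phi$, the \emph{period lattice}, is a free $A$-module of rank $r$ that meets every disc in a finite set. We let $K_\phi$ be the fraction field of the ring $\{x\in\CC_\infty : x\Lambda_\phi\subseteq\Lambda_\phi\}$. The basic example is the Carlitz module $\theta X+X^q$, whose lattice is $\tpi A$ with
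\[
\tpi:=\theta(-\theta)^{1/(q-1)}\prod_{i\geq 1}\bigl(1-\theta^{1-q^i}\bigr)^{-1}.
\]

The transcendence theory of zeta values in this setting begins with Carlitz \cite{Car35}, who showed that $\sum_{a\in A\setminus\{0\}}a^{-n}$ lies in $K\tpi^n$, and with Wade \cite{Wad41}, who showed that $\tpi$ is transcendental. The sums over $A_+$ were expressed through logarithms of Anderson $t$-modules by Anderson and Thakur \cite{AT90} and proved transcendental by Yu \cite{Yu91}. Chang and Yu \cite{CY07} found all their algebraic relations by means of Papanikolas's theory \cite{Pap08}. Building on Chang and Papanikolas \cite{CP12}, Gezmi\c{s} and Namoijam \cite{GN24} obtained the algebraic independence theorem for logarithms that is needed for the Goss $L$-values of Drinfeld modules (see \cite{GNL} and \cite{Ye26}). In each of these works, the special value is first identified with an expression in periods or logarithms.

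We study zeta values for which no such identification is known. Let $L\subset\CC_\infty$ be a finite separable extension of $K$ with only one place $\infty$ above the infinite place of $K$. Let $L_\infty$ be its completion, let $\cO$ be the integral closure of $A$ in $L$, and put $w:=\#\cO^\times$. Every global function field with a marked place arises in this way: take for $\theta$ a function that is regular away from that place and is not a $p$-th power.

We call a form $F\in\cO[x_1,\dots,x_N]$ of degree $e\geq 1$ \emph{definite} if it has no non-trivial zero in $L_\infty^N$. Its \emph{Epstein zeta values} are then the convergent sums
\[
\zeta_F(n):=\sum_{x\in\cO^N\setminus\{0\}}\frac{1}{F(x)^n}\in L_\infty,\qquad n\geq 1.
\]
A theorem of Lang \cite{Lan52} says that a definite form has $N\leq e^2$. We call $F$ \emph{maximal} if it is definite and $N=e^2$. Thus the maximal forms of degree two are the definite quaternary quadratic forms. In every degree, the maximal forms are Zariski dense in the space of all forms in $e^2$ variables (Example~\ref{Ex:forms}). For a general one of degree $e\geq 3$, we know of no Euler product, automorphic form or $t$-motive attached to $\zeta_F$. Our first result is the following.

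\begin{theorem}\label{T:1}
Let $F$ be a maximal form over $\cO$, of any degree.
\begin{itemize}
\item[(i)] For every $n\geq 1$, the value $\zeta_F(n)$ is zero or transcendental over $K$.
\item[(ii)] The positive multiples $n$ of $w$ with $\zeta_F(n)=0$ form a set of natural density zero. Hence $\zeta_F(n)$ is transcendental for almost all multiples $n$ of $w$.
\end{itemize}
\end{theorem}

A divisibility condition is needed in (ii), because the action of $\cO^\times$ forces $\zeta_F(n)=0$ unless $w$ divides $en$. Often there is no exceptional set. For instance, suppose that $q$ is odd, that $\epsilon\in\FF_q$ is not a square, and that $D_1,D_2\in A_+$ have odd degrees. Then
\[
\sum_{x\in A^4\setminus\{0\}}\frac{1}{(x_1^2-\epsilon x_2^2+D_1x_3^2-\epsilon D_2x_4^2)^n}
\]
is transcendental for every positive multiple $n$ of $q-1$. Part (i) also holds for inhomogeneous polynomials, and for sums over the integral points of suitable affine varieties (Theorem~\ref{T:systems}).

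The proof allows us to compare values at different integers and for different forms. By Hayes \cite{Hay79} (see also \cite[Ch.~7]{Gos96}), we may fix $\omega\in\CC_\infty^\times$ such that $\omega\cO$ is the period lattice of a Drinfeld module $\psi$ over $\Ks$. When $L=K$, we take $\omega=\tpi$.

\begin{corollary}\label{C:1}
Let $F_1,\dots,F_k$ be maximal forms over $\cO$, and let $n_1,\dots,n_k\geq 1$.
\begin{itemize}
\item[(i)] Give the variable $X_i$ the weight $n_i$. If a polynomial in $\oK[X_1,\dots,X_k]$ vanishes at $(\zeta_{F_1}(n_1),\dots,\zeta_{F_k}(n_k))$, then so does each of its homogeneous components. In particular, if the $n_i$ are distinct and the values are non-zero, then $1,\zeta_{F_1}(n_1),\dots,\zeta_{F_k}(n_k)$ are linearly independent over $\oK$.
\item[(ii)] Let $u_1,\dots,u_m\in\CC_\infty$ satisfy $\Exp_\psi(u_i)\in\Ks$, and suppose that $\omega,u_1,\dots,u_m$ are linearly independent over $L$. Then $u_1,\dots,u_m$ are algebraically independent over $\oK(\zeta_{F_1}(n_1),\dots,\zeta_{F_k}(n_k))$.
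\end{itemize}
\end{corollary}

Behind Theorem~\ref{T:1} is a result on a much larger class of series. Let $V$ be a vector space over $\FF_q$, possibly of infinite dimension. We call $c:V\to\FF_q$ a \emph{polynomial function} if there is an integer $s$ such that, on every finite dimensional subspace, $c$ is given in linear coordinates by a polynomial of total degree at most $s$. The least such $s\geq 0$ is the \emph{degree} of $c$. Examples on $A$ are all periodic functions, all linear forms, the indicator function of any affine subspace of finite codimension, and the function $\sum b_i\theta^i\mapsto\sum b_ib_{i+1}$. For a polynomial function $c$ on $\Lambda_\phi$, we consider the \emph{twisted Eisenstein series}
\[
E_n(c):=\sum_{\lambda\in\Lambda_\phi\setminus\{0\}}\frac{c(\lambda)}{\lambda^n},\qquad n\geq 1.
\]
Let $\cE_\phi$ be the field generated over $\oK$ by these numbers, for all $c$ and all $n$.

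\begin{theorem}\label{T:2}
Let $\phi$ be a Drinfeld module over $\Ks$ such that $K_\phi$ is separable over $K$. Let $u_1,\dots,u_m\in\CC_\infty$ be linearly independent over $K_\phi$, with $\Exp_\phi(u_i)\in\Ks$ for each $i$. Then $u_1,\dots,u_m$ are algebraically independent over $\cE_\phi$. In particular, for every non-zero period $\lambda_0$, every polynomial function $c$ and every $n\geq1$, the number $\lambda_0^nE_n(c)$ is zero or transcendental over $K$.
\end{theorem}

For the Carlitz module, we obtain an extension of the theorem of Carlitz and Wade to Dirichlet series whose coefficients need be neither periodic nor multiplicative.

\begin{corollary}\label{C:2}
The following statements hold.
\begin{itemize}
\item[(i)] For every polynomial function $c$ on $A$ and every $n\geq1$, the sum $\sum_{a\neq0}c(a)a^{-n}$ is zero or transcendental over $K$.
\item[(ii)] Let $V\subseteq A$ be any $\FF_q$-subspace of finite codimension. If $n$ is a positive multiple of $q-1$ and $z\in K\setminus V$, then both
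\[
\sum_{a\in V\cap A_+}\frac{1}{a^n}\qquad\text{and}\qquad\prod_{a\in V\setminus\{0\}}\Bigl(1-\frac za\Bigr)
\]
are transcendental over $K$.
\item[(iii)] Let $c:A\to\FF_q$ be a non-zero linear form. Then $\sum_{a\in A_+}c(a)/a$ is transcendental over $K$ and determines $c$. It is algebraically independent of $\tpi$ if and only if the sequence $(c(\theta^m))_{m\geq0}$ is not eventually periodic.
\end{itemize}
\end{corollary}

\begin{remark}
For $e=1$, Theorem~\ref{T:1}(i) reduces to the transcendence of $\omega$, which is due to Wade for $L=K$ and to Yu \cite{Yu86} in general. With $\oK$ in place of $\cE_\phi$, the independence statement of Theorem~\ref{T:2} is contained in \cite[Thm.~1.1.1]{CP12}, where no separability is assumed. Corollary~\ref{C:2}(ii) applies to the $\varepsilon$-zeta values that Demangos and Gendron \cite{DG16} attach to an arbitrary element of $K_\infty$. Corollary~\ref{C:2}(iii) exhibits uncountably many distinct values. The periods of $t$-motives over $\oK$ generate a countable field, so all but countably many of these values are transcendental over that field.
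\end{remark}

\begin{remark}
Our results have three limitations. They say nothing about definite forms in fewer than $e^2$ variables, such as ternary quadratic forms. They do not cover sums restricted by a sign condition, which are the analogues of odd zeta values. Finally, we do not decide when $\zeta_F(n)/\omega^n$ is algebraic, so Corollary~\ref{C:1}(i) does not determine the relations within a given weight.
\end{remark}

The idea of the proof is to measure a number by how many independent hyperderivatives it has with respect to $\theta$. The use of these operators in transcendence questions for Drinfeld modules goes back to Denis \cite{Den95}. Maurischat \cite{Mau22} proved that the hyperderivatives of $\tpi$ are algebraically independent, and Namoijam \cite{Nam24} extended this to periods and logarithms of Drinfeld modules. Her theorem, which rests on \cite{Pap08}, is the only deep transcendence result that we use. We show that the twisted Eisenstein series are at the opposite extreme: if $c$ has degree $s$, then the first $J$ hyperderivatives of $E_n(c)$ span a space of dimension $O((\log J)^s)$ (Theorem~\ref{T:slow}). An algebraic relation between numbers of these two kinds would give too many relations when differentiated. This proves Theorem~\ref{T:2}.

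The logarithmic bound comes from a functional identity in several variables (Proposition~\ref{P:poly}). Identities of this type were discovered for the Carlitz module by Pellarin \cite{Pel12} and by Angl\`es and Pellarin \cite{AP14}; see also \cite{PP16}. Related identities for other lattices appear in \cite{Fer25,BP26,HYY26}. We give a short direct proof of the version that we need, in every rank. To reach Theorem~\ref{T:1}, we then show that the number of representations of $a$ by a maximal form is, modulo $p$, a polynomial function of $a$. This uses the familiar proof of the Chevalley--Warning theorem (see \cite{Ax64}), applied exactly at the boundary where that theorem ceases to give divisibility by $p$.

The paper is organized as follows. Section~\ref{S:prelim} collects what we need on Anderson generating functions, hyperderivatives and polynomial functions. We study the series $E_n(c)$ in \S\ref{S:Eis} and the representation numbers in \S\ref{S:rep}. Theorem~\ref{T:2} is proved in \S\ref{S:proofE}, and Theorem~\ref{T:1} in \S\ref{S:proofZ}.

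\section{Drinfeld modules}\label{S:prelim}

In this section and the next, $\phi$ is a fixed Drinfeld module as in \eqref{E:phi}. We abbreviate $\Lambda_\phi$ to $\Lambda$ and fix an $A$-basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$. If $\Exp_\phi(u)\in\Ks$, then $u\in\Kis$ (see \cite[p.~6]{Den95} or \cite[\S1.1]{Nam24}). Therefore
\[
M:=K_\infty(a_1,\dots,a_r,\lambda_1,\dots,\lambda_r)
\]
is a finite separable extension of $K_\infty$. In particular, it is complete.

\subsection{Tate algebras and linear forms}\label{SS:Tate}
For $s\geq1$, let $\TT_s$ be the algebra of series $g=\sum_{\bm}g_{\bm}\bt^{\bm}$ in $\bt=(t_1,\dots,t_s)$ whose coefficients $g_{\bm}\in\CC_\infty$ tend to $0$. It is complete for the norm $\lVert g\rVert:=\max|g_{\bm}|$. When $s=1$, we write $\TT$ and $t$. The \emph{$k$-th twist} $g^{(k)}:=\sum g_{\bm}^{q^k}\bt^{\bm}$ defines a ring automorphism of $\TT_s$, which we apply to matrices entrywise.

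Any family $\gamma=(\gamma_{\bm})$ of elements of $\FF_q$ defines a continuous $\CC_\infty$-linear form
\[
T_\gamma:\TT_s\to\CC_\infty,\qquad T_\gamma(g):=\sum_{\bm}\gamma_{\bm}g_{\bm}.
\]
It sends series with coefficients in $M$ into $M$. Since $\gamma_{\bm}^q=\gamma_{\bm}$, it satisfies
\begin{equation}\label{E:Ttwist}
T_\gamma(g^{(k)})=T_\gamma(g)^{q^k}.
\end{equation}

\subsection{Anderson generating functions}
For $i\geq0$, put $y_i(z):=\Exp_\phi(z/\theta^{i+1})$. For $0\leq i\leq m$, we have
\begin{equation}\label{E:tower}
y_i(z)=\phi_{t^{m-i}}(y_m(z)),\qquad \Exp_\phi(z)=\phi_{t^{m+1}}(y_m(z)).
\end{equation}
The polynomial $\phi_{t^{m+1}}(X)$ has degree $q^{r(m+1)}$ and derivative $\theta^{m+1}$. Its roots therefore lie in $\Ks$, and $y_m$ maps $\Lambda/\theta^{m+1}\Lambda$ bijectively onto the set of roots.

The \emph{Anderson generating function} of $\lambda\in\Lambda$ is
\[
f_\lambda(t):=\sum_{i\geq0}y_i(\lambda)t^i\in\TT .
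\]
Its coefficients lie in $M$, and it is $\FF_q$-linear in $\lambda$. Comparing coefficients gives
\begin{equation}\label{E:AGF}
f_{\theta\lambda}=tf_\lambda=\theta f_\lambda+a_1f_\lambda^{(1)}+\dots+a_rf_\lambda^{(r)}.
\end{equation}
Let $\Upsilon$ be the matrix with entry $f_{\lambda_j}^{(h)}$ in row $j$ and column $h$, where $1\leq j\leq r$ and $0\leq h<r$. It belongs to $\GL_r(\TT)$ by \cite[Prop.~6.2.4]{GP19}. We put $\Psi=(\Psi_{hj}):=\Upsilon^{-1}$, and note that its entries also have their coefficients in $M$. By \eqref{E:AGF}, we have $\Upsilon^{(1)}=\Upsilon\Theta$ for a companion matrix $\Theta\in\Mat_r(\Ks[t])$ whose entries have degree at most one in $t$. Hence $\Psi=\Theta\Psi^{(1)}$, and so
\begin{equation}\label{E:Psi}
\Psi^{(k)}=\Theta^{(k)}\Theta^{(k+1)}\cdots\Theta^{(\ell-1)}\Psi^{(\ell)},\qquad 0\leq k\leq\ell .
\end{equation}

For $\lambda=\sum_jb_j(\theta)\lambda_j\in\Lambda$, put $\chi_j(\lambda;t):=b_j(t)\in\FF_q[t]$. Then $f_\lambda=\sum_j\chi_j(\lambda;t)f_{\lambda_j}$ by \eqref{E:AGF}. In particular, $\lVert f_\lambda\rVert$ is bounded independently of $\lambda$. Taking the twists of orders $k,\dots,k+r-1$ of this identity and inverting $\Upsilon^{(k)}$, we find
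\begin{equation}\label{E:chi}
\chi_j(\lambda;t)=\sum_{h=0}^{r-1}f_\lambda^{(k+h)}(t)\,\Psi_{hj}^{(k)}(t),\qquad k\geq 0 .
\end{equation}

\subsection{Hyperderivatives}
The $\FF_q$-linear operators $\pd^j$ given by $\pd^j(\theta^m)=\binom mj\theta^{m-j}$ extend by continuity to $K_\infty$. They then extend uniquely to $\Kis$ in such a way that $\pd^0$ is the identity and
\[
\cD:\Kis\to\Kis[[\varepsilon]],\qquad \cD(x):=\sum_{j\geq0}\pd^j(x)\varepsilon^j,
\]
is a ring homomorphism. They preserve $K$ and $\Ks$. The identity $\cD(x^p)=\cD(x)^p$ gives, for $x,y\in\Kis$,
\begin{equation}\label{E:hyper}
\pd^{p^aj}(x^{p^a})=\pd^j(x)^{p^a},\qquad\text{and}\qquad \pd^j(x^{q^\ell}y)=x^{q^\ell}\pd^j(y)\ \text{ if } j<q^\ell .
\end{equation}

\begin{theorem}[{Namoijam \cite[Cor.~1.1.5]{Nam24}}]\label{T:Nam}
Suppose that $K_\phi$ is separable over $K$. Let $u_1,\dots,u_m\in\CC_\infty$ be linearly independent over $K_\phi$, with $\Exp_\phi(u_i)\in\Ks$. Then the elements $\pd^j(u_i)$, for $j\geq0$ and $1\leq i\leq m$, are algebraically independent over $\oK$.
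\end{theorem}

The cited result concerns the hyperderivatives of all the quasi-logarithms attached to a basis of the de Rham module. We have kept only the quasi-logarithms $\Exp_\phi(u_i)-u_i$, whose hyperderivatives differ from those of $-u_i$ by elements of $\Ks$. The $u_i$ are allowed to be periods.

\subsection{Polynomial functions}
The linear forms of \S\ref{SS:Tate} describe all polynomial functions on the lattice.

\begin{lemma}\label{L:polyfun}
A polynomial function $c$ on $\Lambda$ is the sum of a constant and finitely many functions of the form
\begin{equation}\label{E:basicc}
\lambda\longmapsto T_\gamma\bigl(\chi_{j_1}(\lambda;t_1)\cdots\chi_{j_s}(\lambda;t_s)\bigr),\qquad 1\leq s\leq\deg c .
\end{equation}
\end{lemma}

\begin{proof}
The elements $\theta^m\lambda_j$ form an $\FF_q$-basis of $\Lambda$. The corresponding coordinate $b_{j,m}(\lambda)$ is the coefficient of $t^m$ in $\chi_j(\lambda;t)$. On the span of finitely many basis vectors, $c$ is given by a unique polynomial of degree less than $q$ in each coordinate. This polynomial has total degree at most $\deg c$, because reducing exponents does not raise the degree. By uniqueness, these polynomials are compatible under restriction. Thus $c$ is a possibly infinite $\FF_q$-linear combination of monomials of degree at most $\deg c$ in the $b_{j,m}$.

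Write each non-constant monomial in one chosen way as $b_{j_1,m_1}\cdots b_{j_s,m_s}$. There are finitely many possible tuples $(j_1,\dots,j_s)$, and the terms with a given tuple add up to a function of the form \eqref{E:basicc}.
\end{proof}

\section{The Eisenstein series \texorpdfstring{$E_n(c)$}{En(c)}}\label{S:Eis}

Throughout this section, $n\geq1$ is fixed, and $\sum'$ denotes a sum over $\lambda\in\Lambda\setminus\{0\}$. We aim to bound the span of the hyperderivatives of $E_n(c)$. No hypothesis on $K_\phi$ is needed for this.

\subsection{A functional identity}
We begin with coefficients that are periodic modulo a power of $\theta$. By Lagrange interpolation, every function $\Lambda/\theta^{m+1}\Lambda\to\Ks$ equals $g\circ y_m$ for some $g\in\Ks[X]$ of degree less than $q^{r(m+1)}$.

\begin{lemma}\label{L:periodic}
Let $g\in\Ks[X]$ have degree less than $q^{r(m+1)}$. Then $\sum' g(y_m(\lambda))\lambda^{-n}$ lies in $\Ks$, and it is zero if $X^{n+1}$ divides $g$.
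\end{lemma}

\begin{proof}
We have the partial fraction expansion
\[
\frac{g(X)}{\phi_{t^{m+1}}(X)}=\sum_{\mu\in\Lambda/\theta^{m+1}\Lambda}\frac{g(y_m(\mu))}{\theta^{m+1}(X-y_m(\mu))}.
\]
Logarithmic differentiation of $\Exp_\phi(z)=z\prod_{\lambda\neq0}(1-z/\lambda)$ gives $1/\Exp_\phi(z)=\sum_{\lambda}1/(z-\lambda)$. It follows that
\[
\frac{1}{\theta^{m+1}(y_m(z)-y_m(\mu))}=\sum_{\lambda\in\mu+\theta^{m+1}\Lambda}\frac{1}{z-\lambda}.
\]
We substitute $X=y_m(z)$ and use \eqref{E:tower}. For small $z\neq 0$, this yields
\[
\frac{g(y_m(z))}{\Exp_\phi(z)}=\sum_{\lambda\in\Lambda}\frac{g(y_m(\lambda))}{z-\lambda}
=\frac{g(0)}{z}-\sum_{i\geq1}z^{i-1}\,{\sum}'\,\frac{g(y_m(\lambda))}{\lambda^{i}}.
\]
The left side lies in $\Ks((z))$, and it lies in $z^n\Ks[[z]]$ if $X^{n+1}$ divides $g$. Both assertions follow by comparing coefficients of $z^{n-1}$.
\end{proof}

\begin{proposition}[{cf.\ \cite[Thm.~1]{AP14}}]\label{P:poly}
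Let $s\geq1$, and let $k_1,\dots,k_s$ be integers with $q^{k_\nu}>n$. Then
\[
P:={\sum}'\,\frac{f_\lambda^{(k_1)}(t_1)\cdots f_\lambda^{(k_s)}(t_s)}{\lambda^n}\in\TT_s
\]
is a polynomial with coefficients in $\Ks$.
\end{proposition}

\begin{proof}
The series converges because the norms $\lVert f_\lambda\rVert$ are bounded. The coefficient of $t_1^{i_1}\cdots t_s^{i_s}$ in $P$ is
\[
S:={\sum}'\,\lambda^{-n}\prod_{\nu=1}^sy_{i_\nu}(\lambda)^{q^{k_\nu}}.
\]
Put $m:=\max i_\nu$. The product is a function $\Lambda/\theta^{m+1}\Lambda\to\Ks$, so $S\in\Ks$ by Lemma~\ref{L:periodic}.

Put $Q:=q^{k_1}+\dots+q^{k_s}$, and choose an integer $\kappa$ with $q^{r\kappa}>Q$. We claim that $S=0$ whenever $m\geq s\kappa$, which will finish the proof. The set $\{-1,i_1,\dots,i_s\}$ has at most $s+1$ elements, and its extreme elements differ by $m+1>s\kappa$. It therefore has an element $u<m$ such that every $i_\nu>u$ satisfies $i_\nu\geq u+\kappa$.

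The product of the factors with $i_\nu\leq u$ is a function on $\Lambda/\theta^{u+1}\Lambda$. So it equals $g_0(y_u(\lambda))$ for some $g_0\in\Ks[X]$ of degree at most $q^{r(u+1)}-1$. If $u=-1$, the product is empty and we take $g_0=1$. By \eqref{E:tower}, the whole product equals $g(y_m(\lambda))$, where
\[
g(X):=g_0(\phi_{t^{m-u}}(X))\prod_{i_\nu>u}\phi_{t^{m-i_\nu}}(X)^{q^{k_\nu}}.
\]
Our choices of $\kappa$ and $u$ give
\[
\deg g\leq\bigl(q^{r(u+1)}-1\bigr)q^{r(m-u)}+Q\,q^{r(m-u-\kappa)}<q^{r(m+1)}.
\]
Moreover, an index with $i_\nu=m$ contributes the factor $X^{q^{k_\nu}}$, so $X^{n+1}$ divides $g$. Lemma~\ref{L:periodic} now shows that $S=0$.
\end{proof}

\subsection{Hyperderivatives of \texorpdfstring{$E_n(c)$}{En(c)}}
The next theorem is the main estimate of the paper.

\begin{theorem}\label{T:slow}
Let $c$ be a polynomial function on $\Lambda$. Then $E_n(c)\in\Kis$, and as $J\to\infty$,
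\[
\dim_{\Ks}\Span_{\Ks}\{\pd^j(E_n(c)) : 0\leq j<J\}=O\bigl((\log J)^{\deg c}\bigr).
\]
\end{theorem}

\begin{proof}
The series converges in $M$, so $E_n(c)\in\Kis$. If $c$ is constant, then $E_n(c)\in\Ks$ by Lemma~\ref{L:periodic}, and the dimension is at most one. Since $E_n(c)$ is additive in $c$, Lemma~\ref{L:polyfun} reduces us to proving the bound $O((\log J)^s)$ for the function \eqref{E:basicc}. In that case, the continuity of $T_\gamma$ gives $E_n(c)=T_\gamma(\cL)$, where
\[
\cL:={\sum}'\,\frac{\chi_{j_1}(\lambda;t_1)\cdots\chi_{j_s}(\lambda;t_s)}{\lambda^n}\in\TT_s .
\]

For $\bh\in\{0,\dots,r-1\}^s$, put $\Psi_{\bh}:=\Psi_{h_1j_1}(t_1)\cdots\Psi_{h_sj_s}(t_s)$. Fix $k$ with $q^k>n$. Substituting \eqref{E:chi} into $\cL$, we get
\[
\cL=\sum_{\bh}P_{\bh}\Psi_{\bh}^{(k)},\qquad P_{\bh}:={\sum}'\,\lambda^{-n}\prod_{\nu=1}^sf_\lambda^{(k+h_\nu)}(t_\nu).
\]
By Proposition~\ref{P:poly}, the $P_{\bh}$ lie in $\Ks[\bt]$. Choose $B$ larger than all their partial degrees.

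Now let $\ell\geq k$. We apply \eqref{E:Psi} in each of the $s$ variables, which raises each partial degree by at most $\ell$. The result is an expression
\[
\cL=\sum_{\bh}\ \sum_{\bm}\alpha_{\bh,\bm}\,\bt^{\bm}\Psi_{\bh}^{(\ell)},\qquad \alpha_{\bh,\bm}\in\Ks,
\]
in which $\bm$ runs over $\{0,\dots,B+\ell-1\}^s$ and the coefficients depend on $\ell$. Put $\xi_{\bh,\bm}:=T_\gamma(\bt^{\bm}\Psi_{\bh})$, which is an element of $M\subset\Kis$. By \eqref{E:Ttwist},
\[
E_n(c)=\sum_{\bh,\bm}\alpha_{\bh,\bm}\,\xi_{\bh,\bm}^{q^\ell}.
\]
For $j<q^\ell$, it follows from \eqref{E:hyper} that
\[
\pd^j(E_n(c))=\sum_{\bh,\bm}\pd^j(\alpha_{\bh,\bm})\,\xi_{\bh,\bm}^{q^\ell},
\]
and here $\pd^j(\alpha_{\bh,\bm})\in\Ks$. Thus the first $q^\ell$ hyperderivatives of $E_n(c)$ lie in the span of $r^s(B+\ell)^s$ elements. It remains to take $\ell=\max(k,\lceil\log_qJ\rceil)$.
\end{proof}

\section{The representation numbers of maximal forms}\label{S:rep}

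We return to the field $L$ of the introduction. Let $v$ be the valuation of $L_\infty$ with value group $\ZZ$, and let $\FF_\infty$ be the residue field, of degree $d_\infty$ over $\FF_q$. For $m\geq0$, put $\cO(m):=\{a\in\cO : v(a)\geq-m\}$. The Riemann--Roch theorem gives
\begin{equation}\label{E:RR}
\dim_{\FF_q}\cO(m)=d_\infty m+O(1).
\end{equation}
It costs nothing to allow lower order terms and side conditions.

\begin{definition}\label{D:system}
Let $\bF=(F_0,\dots,F_b)$ be polynomials in $\cO[x_1,\dots,x_N]$ of degrees $e_0,\dots,e_b\geq1$. We call $\bF$ a \emph{maximal system} if $N=e_0^2+\dots+e_b^2$ and the leading forms $F_i^{\mathrm{top}}$ have no common non-trivial zero in $L_\infty^N$. We then put
\[
X_{\bF}:=\{x\in\cO^N : F_1(x)=\dots=F_b(x)=0\},\qquad R_{\bF}(a):=\#\{x\in X_{\bF} : F_0(x)=a\}.
\]
\end{definition}

A maximal form $F$ is a maximal system with $b=0$, and we then write $R_F$.

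\begin{example}\label{Ex:forms}
(i) Let $\varpi$ be a uniformizer of $L_\infty$, and let $\mathrm{N}$ be the norm form of the unramified extension of degree $e$. Consider $\sum_{i=0}^{e-1}\varpi^i\,\mathrm{N}(\mathbf{x}_i)$, where each $\mathbf{x}_i$ is a block of $e$ variables. Its non-zero summands have distinct valuations modulo $e$, so it has no non-trivial zero. By compactness of the unit sphere, the same holds for all sufficiently close forms. Taking those with coefficients in $L$ and clearing denominators, we obtain a Zariski dense set of maximal forms.

(ii) Let $F=x_1^2-\epsilon x_2^2+D_1x_3^2-\epsilon D_2x_4^2$ be as in the introduction. On non-zero vectors over $K_\infty$, the first binary form takes values of even degree and the second takes values of odd degree, with no cancellation of leading terms. So $F$ is maximal. It takes a value in $\FF_q^\times$ at exactly $q^2-1$ points of $A^4$. Hence $\zeta_F(n)\equiv-1\pmod{1/\theta}$ whenever $q-1$ divides $n$, and in particular $\zeta_F(n)\neq0$.
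\end{example}

\subsection{The function \texorpdfstring{$R_{\bF}$}{RF} modulo \texorpdfstring{$p$}{p}}
Fix a maximal system $\bF$, and an integer $C_0\geq0$ such that all its coefficients lie in $\cO(C_0)$.

\begin{lemma}\label{L:proper}
There is an integer $C\geq0$ with the following property. If $m\geq0$, $x\in X_{\bF}$ and $F_0(x)\in\cO(e_0m)$, then $x\in\cO(m+C)^N$. In particular, each $R_{\bF}(a)$ is finite.
\end{lemma}

\begin{proof}
By compactness, there is an integer $C_1\geq0$ such that every $x\in L_\infty^N$ with $\min_jv(x_j)=0$ satisfies $v(F_i^{\mathrm{top}}(x))\leq C_1$ for some $i$. Put $C:=C_0+C_1$. Let $x$ be as in the statement, and suppose that $\min_jv(x_j)=-h$ with $h>C$. For some $i$, we have
\[
v(F_i^{\mathrm{top}}(x))\leq C_1-e_ih<-C_0-(e_i-1)h .
\]
The right side is a lower bound for the valuations of the other terms of $F_i(x)$. So $v(F_i(x))\leq C_1-e_ih$. In particular $F_i(x)\neq0$, which forces $i=0$. Then $-e_0m\leq C_1-e_0h$, and $h\leq m+C$.
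\end{proof}

\begin{proposition}\label{P:CW}
The map $a\mapsto R_{\bF}(a)\bmod p$ is a polynomial function on $\cO$.
\end{proposition}

\begin{proof}
The subspaces $\cO(e_0m)$ exhaust $\cO$, so it suffices to bound the degree on $\cO(e_0m)$ independently of $m$. Put
\[
W:=\cO(m+C)^N,\qquad W_i:=\cO\bigl(e_i(m+C)+C_0\bigr)\quad(0\leq i\leq b),
\]
and choose $\FF_q$-bases of these spaces. Then $F_i$ maps $W$ to $W_i$, and its coordinates $F_{ij}$ are polynomials of degree at most $e_i$ in the coordinates of $W$. Let $a\in\cO(e_0m)\subseteq W_0$ have coordinates $\alpha_j$. By Lemma~\ref{L:proper}, we have in $\FF_q$
\[
R_{\bF}(a)=\sum_{x\in W}\ \prod_j\Bigl(1-(F_{0j}(x)-\alpha_j)^{q-1}\Bigr)\prod_{i=1}^b\prod_j\Bigl(1-F_{ij}(x)^{q-1}\Bigr).
\]
Give weight $1$ to the coordinates of $x$ and weight $e_0$ to the $\alpha_j$. Every monomial of the summand then has weight at most $(q-1)\sum_ie_i\dim W_i$. On the other hand, a monomial in the coordinates of $x$ has sum zero over $W$ unless its degree is at least $(q-1)\dim W$. The sum is therefore a polynomial in the $\alpha_j$ of degree at most
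\[
\frac{q-1}{e_0}\Bigl(\sum_{i=0}^be_i\dim W_i-\dim W\Bigr).
\]
By \eqref{E:RR}, the expression in parentheses is $d_\infty m(\sum_ie_i^2-N)+O(1)$. This is bounded because $\bF$ is maximal.
\end{proof}

\subsection{Non-vanishing of \texorpdfstring{$\zeta_F(n)$}{the zeta values}}

\begin{proposition}\label{P:nonzero}
Let $F$ be a maximal form. The positive multiples $n$ of $w$ with $\zeta_F(n)=0$ have density zero.
\end{proposition}

\begin{proof}
For $a\in\cO\setminus\{0\}$, let $\rho(a)\in\FF_p$ be the class of $\sum_{\epsilon\in\cO^\times}R_F(\epsilon a)$. If $w$ divides $n$, then
\[
\zeta_F(n)=\sum_{a\in(\cO\setminus\{0\})/\cO^\times}\rho(a)a^{-n}.
\]

We first check that $\rho$ is not identically zero. Let $Y_m$ be the finite set of $x\in\cO^N$ with $F(x)\in\cO(em)$, and let $x^0:=(1,0,\dots,0)$. For $x\in Y_m$, Lemma~\ref{L:proper} gives
\[
v\bigl(F(x+x^0)-F(x)\bigr)\geq-C_0-(e-1)(m+C).
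\]
For large $m$, this is at least $-em$. Translation by $x^0$ then permutes $Y_m$ in cycles of length $p$, so $p$ divides $\#Y_m$. Since $R_F(0)=1$, the sum of $\rho$ over $(\cO(em)\setminus\{0\})/\cO^\times$ is $-1$.

Among the classes with $\rho\neq0$, let $\beta_1,\dots,\beta_h$ represent those of largest valuation. Write $\beta_1/\beta_i=\epsilon_i\eta_i$ with $\epsilon_i\in\FF_\infty^\times$ and $v(\eta_i-1)>0$. The $\eta_i$ are distinct, since a root of unity in $L$ belongs to $\cO^\times$. Fix a class $n_0$ modulo $\#\FF_\infty^\times$ that is divisible by $w$, and define a continuous function
\[
g:\ZZ_p\to L_\infty,\qquad g(\nu):=\sum_{i=1}^h\rho(\beta_i)\epsilon_i^{n_0}\eta_i^{\nu}.
\]
For every positive $n$ in the class $n_0$, we have
\begin{equation}\label{E:lead}
v\bigl(\beta_1^n\zeta_F(n)-g(n)\bigr)\geq n .
\end{equation}

We claim that the zero set $Z$ of $g$ has Haar measure zero. The elements $\eta_i^{p^m}$ are distinct, so by Vandermonde's determinant $Z$ contains no progression $\nu,\nu+p^m,\dots,\nu+(h-1)p^m$. In other words, $\bigcap_{i=0}^{h-1}(Z-ip^m)$ is empty for every $m$. By the continuity of translation in $L^1(\ZZ_p)$, the measure of this intersection tends to that of $Z$ as $m\to\infty$. This proves the claim.

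The sets $Z_B:=\{\nu : v(g(\nu))\geq B\}$ are open and closed, and they decrease to $Z$. So their measures tend to $0$ as $B\to\infty$. If $n\geq B$ lies in the class $n_0$ and $\zeta_F(n)=0$, then $n\in Z_B$ by \eqref{E:lead}. The upper density of such $n$ is thus at most the measure of $Z_B$, for every $B$. There are finitely many classes $n_0$, and the proposition follows.
\end{proof}

\section{The proof of the main result for \texorpdfstring{$E_n(c)$}{En(c)}}\label{S:proofE}

\subsection{Counting hyperderivatives}
For a finite set $S\subset\Kis$ and $J\geq1$, let $K_J(S)$ be the field generated over $K$ by the $\pd^j(x)$ with $x\in S$ and $0\leq j<J$.

\begin{lemma}\label{L:alg}
Let $y\in\Kis$ be algebraic over $K(S)$. There is an integer $a\geq0$ such that $\pd^j(y)$ is algebraic over $K_J(S)$ whenever $p^aj<J$.
\end{lemma}

\begin{proof}
Choose $a$ so that $z:=y^{p^a}$ is separable over $K(S)$, and let $P(X)=\sum_i\pi_iX^i$ be its minimal polynomial. Each $\pi_i$ is a rational function of the elements of $S$, and $\cD$ is a ring homomorphism. So the coefficients of $\cD(\pi_i)$ modulo $\varepsilon^J$ lie in $K_J(S)$. For $0<j<J$, the coefficient of $\varepsilon^j$ in the identity $\sum_i\cD(\pi_i)\cD(z)^i=0$ shows that
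\[
P'(z)\,\pd^j(z)\in K_J(S)\bigl[z,\pd^1(z),\dots,\pd^{j-1}(z)\bigr].
\]
As $P'(z)\neq0$, induction gives $\pd^j(z)\in K_J(S)(z)$ for all $j<J$. Finally, $\pd^j(y)^{p^a}=\pd^{p^aj}(z)$ by \eqref{E:hyper}.
\end{proof}

\begin{proposition}\label{P:count}
Let $u_1,\dots,u_m\in\Kis$ be such that all the $\pd^j(u_i)$ are algebraically independent over $K$. Let $S_0\subset\Kis$ be a finite set with $\trdeg_KK_J(S_0)=o(J)$ as $J\to\infty$. Then $u_1,\dots,u_m$ are algebraically independent over $K(S_0)$.
\end{proposition}

\begin{proof}
Suppose not. After reordering, $u_m$ is algebraic over $K(S)$, where $S:=S_0\cup\{u_1,\dots,u_{m-1}\}$. Let $a$ be given by Lemma~\ref{L:alg} for $y=u_m$. The algebraic closure of $K_J(S)$ contains the $\pd^j(u_i)$ with $i<m$ and $j<J$, and also the $\pd^j(u_m)$ with $j<J/p^a$. These are algebraically independent, so
\[
(m-1)J+\frac{J}{p^a}\leq\trdeg_KK_J(S)\leq(m-1)J+\trdeg_KK_J(S_0).
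\]
This fails for large $J$.
\end{proof}

\subsection{The proof of Theorem~\ref{T:2}}

\begin{proof}[Proof of Theorem~\ref{T:2}]
An algebraic dependence over $\cE_\phi$ involves only a finite set $S_0$ of the numbers $E_n(c)$. Since $\oK(S_0)$ is algebraic over $K(S_0)$, it suffices to prove independence over $K(S_0)$. If $s$ bounds the degrees of the functions $c$ that occur, then Theorem~\ref{T:slow} gives
\[
\trdeg_KK_J(S_0)=O((\log J)^s).
\]
The first assertion now follows from Theorem~\ref{T:Nam} and Proposition~\ref{P:count}.

Taking $m=1$, we see that a non-zero period $\lambda_0$ is transcendental over $\cE_\phi$. If $\lambda_0^nE_n(c)$ were a non-zero element of $\oK$, then $\lambda_0^n$ would lie in $\cE_\phi$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:2}]
Let $\phi$ be the Carlitz module, so that $K_\phi=K$. We identify $A$ with $\Lambda_\phi$ by $a\mapsto\tpi a$. Then $\sum_{a\neq0}c(a)a^{-n}=\tpi^nE_n(c)$, and (i) follows from Theorem~\ref{T:2}.

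For (ii), note that an affine subspace defined by finitely many affine equations $l_i=0$ has the polynomial indicator function $\prod_i(1-l_i^{q-1})$. If $q-1$ divides $n$, then the sum over $V\cap A_+$ is the negative of the sum over $V\setminus\{0\}$. It is non-zero, because $V$ has only one monic element of least degree. So it is transcendental by (i).

Next, write $z=b/d$ with $b,d\in A$. The entire function $e_V(X):=X\prod_{a\in V\setminus\{0\}}(1-X/a)$ is additive with derivative $1$. Hence
\[
\frac1{e_V(z)}=\sum_{a\in V}\frac1{z-a}=d\sum_{a\in b+dV}\frac1a .
\]
This number is non-zero, and $b+dV$ is an affine subspace of finite codimension in $A$ that does not contain $0$. So $e_V(z)/z$ is transcendental by (i).

For (iii), we use Pellarin's identity \cite[Thm.~1]{Pel12}
\[
\sum_{a\in A_+}\frac{a(t)}{a}=\prod_{i\geq1}\frac{1-t/\theta^{q^i}}{1-\theta/\theta^{q^i}}
\]
in $\TT$. Applying $T_\gamma$ with $\gamma_m=c(\theta^m)$, we obtain
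\[
\sum_{a\in A_+}\frac{c(a)}a=\frac{\tpi\,\xi}{\theta(-\theta)^{1/(q-1)}},\qquad
\xi:=\sum_{I}(-1)^{\#I}\,c(\theta^{\#I})\,\theta^{-\sum_{i\in I}q^i},
\]
where $I$ runs over the finite sets of positive integers. The exponents in $\xi$ are distinct. Thus $\xi$ determines $c$, and $\xi\neq0$. The left side equals $-\tpi E_1(c)$, so it is transcendental and $\xi\in\cE_\phi$. By Theorem~\ref{T:2}, it is algebraically independent of $\tpi$ exactly when $\xi$ is transcendental.

By Christol's theorem \cite{CKMR80}, $\xi$ is algebraic if and only if its coefficient of $\theta^{-k}$ is computed by a finite automaton from the base $q$ digits of $k$. Such an automaton exists if $(c(\theta^m))_m$ is eventually periodic. Conversely, any automaton gives an eventually periodic sequence of outputs on the words $1\cdots10$. The output on the word with $m$ ones is $(-1)^mc(\theta^m)$, which completes the proof.
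\end{proof}

\section{The proof of the main result for \texorpdfstring{$\zeta_F(n)$}{Epstein zeta values}}\label{S:proofZ}

Recall that $\psi$ is a Drinfeld module over $\Ks$ with period lattice $\omega\cO$. The multiplier ring of this lattice is $\cO$. So $K_\psi=L$ is separable over $K$, and Theorem~\ref{T:2} applies to $\psi$. For a maximal system $\bF$ and $n\geq1$, put
\[
\zeta_{\bF}(n):=\sum_{\substack{x\in X_{\bF}\\ F_0(x)\neq0}}\frac{1}{F_0(x)^n}.
\]
The series converges by Lemma~\ref{L:proper}.

\begin{theorem}\label{T:systems}
For every maximal system $\bF$ and every $n\geq1$, we have $\zeta_{\bF}(n)\in\omega^n\cE_\psi$. In particular, $\zeta_{\bF}(n)$ is zero or transcendental over $K$.
\end{theorem}

\begin{proof}
Define $c:\omega\cO\to\FF_q$ by $c(\omega a):=R_{\bF}(a)\bmod p$. This is a polynomial function by Proposition~\ref{P:CW}. Grouping the terms according to the value of $F_0$, we find
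\[
\zeta_{\bF}(n)=\sum_{a\in\cO\setminus\{0\}}\frac{R_{\bF}(a)}{a^n}=\omega^nE_n(c).
\]
The last assertion follows from Theorem~\ref{T:2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
Part (i) is Theorem~\ref{T:systems} for the system consisting of $F$ alone. Part (ii) then follows from Proposition~\ref{P:nonzero}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:1}]
By Theorem~\ref{T:systems}, we may write $\zeta_{F_i}(n_i)=\omega^{n_i}\xi_i$ with $\xi_i\in\cE_\psi$. Let $P=\sum_dP_d$ be a polynomial over $\oK$ that vanishes at these values, where $P_d$ is homogeneous of weight $d$. Then
\[
\sum_d\omega^dP_d(\xi_1,\dots,\xi_k)=0 .
\]
Since $\omega$ is transcendental over $\cE_\psi$, every term of this sum is zero. The $d$-th term is the value of $P_d$ at $(\zeta_{F_1}(n_1),\dots,\zeta_{F_k}(n_k))$, so (i) holds.

Under the hypotheses of (ii), Theorem~\ref{T:2} shows that $\omega,u_1,\dots,u_m$ are algebraically independent over $\cE_\psi$. Hence $u_1,\dots,u_m$ are algebraically independent over $\cE_\psi(\omega)$, and this field contains $\oK$ and all the $\zeta_{F_i}(n_i)$.
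\end{proof}

\begin{thebibliography}{CKMR80}

\bibitem[AT90]{AT90} G.~W.~Anderson and D.~S.~Thakur, \emph{Tensor powers of the Carlitz module and zeta values}, Ann. of Math. (2) \textbf{132} (1990), 159--191.

\bibitem[AP14]{AP14} B.~Angl\`es and F.~Pellarin, \emph{Functional identities for $L$-series values in positive characteristic}, J. Number Theory \textbf{142} (2014), 223--251.

\bibitem[Ax64]{Ax64} J.~Ax, \emph{Zeroes of polynomials over finite fields}, Amer. J. Math. \textbf{86} (1964), 255--261.

\bibitem[BP26]{BP26} A.~Bassil and M.~Papanikolas, \emph{Dual Gauss--Thakur sums for Drinfeld modules}, arXiv:2611.24675.

\bibitem[Car35]{Car35} L.~Carlitz, \emph{On certain functions connected with polynomials in a Galois field}, Duke Math. J. \textbf{1} (1935), 137--168.

\bibitem[CP12]{CP12} C.-Y.~Chang and M.~A.~Papanikolas, \emph{Algebraic independence of periods and logarithms of Drinfeld modules}, with an appendix by B.~Conrad, J. Amer. Math. Soc. \textbf{25} (2012), 123--150.

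\bibitem[CY07]{CY07} C.-Y.~Chang and J.~Yu, \emph{Determination of algebraic relations among special zeta values in positive characteristic}, Adv. Math. \textbf{216} (2007), 321--345.

\bibitem[CKMR80]{CKMR80} G.~Christol, T.~Kamae, M.~Mend\`es France and G.~Rauzy, \emph{Suites alg\'ebriques, automates et substitutions}, Bull. Soc. Math. France \textbf{108} (1980), 401--419.

\bibitem[DG16]{DG16} L.~Demangos and T.~M.~Gendron, \emph{Quantum $j$-invariant in positive characteristic I: definition and convergence}, Arch. Math. (Basel) \textbf{107} (2016); arXiv:1512.03780.

\bibitem[Den95]{Den95} L.~Denis, \emph{D\'eriv\'ees d'un module de Drinfeld et transcendance}, Duke Math. J. \textbf{80} (1995), 1--13.

\bibitem[Dri74]{Dri74} V.~G.~Drinfeld, \emph{Elliptic modules}, Math. USSR-Sb. \textbf{23} (1974), 561--592.

\bibitem[Fer25]{Fer25} G.~H.~Ferraro, \emph{A duality result about special functions for Drinfeld modules of arbitrary rank}, Res. Math. Sci. \textbf{12} (2025), article 23.

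\bibitem[GN24]{GN24} O.~Gezmi\c{s} and C.~Namoijam, \emph{On the algebraic independence of logarithms of Anderson $t$-modules}, arXiv preprint, July 2024.

\bibitem[GN]{GNL} O.~Gezmi\c{s} and C.~Namoijam, \emph{On the transcendence of special values of Goss $L$-functions attached to Drinfeld modules}, arXiv preprint.

\bibitem[GP19]{GP19} O.~Gezmi\c{s} and M.~A.~Papanikolas, \emph{The de Rham isomorphism for Drinfeld modules over Tate algebras}, J. Algebra \textbf{525} (2019), 454--496.

\bibitem[Gos96]{Gos96} D.~Goss, \emph{Basic Structures of Function Field Arithmetic}, Springer, Berlin, 1996.

\bibitem[Hay79]{Hay79} D.~R.~Hayes, \emph{Explicit class field theory in global function fields}, in: Studies in Algebra and Number Theory, Academic Press, New York, 1979, 173--217.

\bibitem[HYY26]{HYY26} C.~Hu, S.~S.-T.~Yau and L.~Yu, \emph{Multivariate Pellarin $L$-values on algebraic curves}, arXiv:2611.10495.

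\bibitem[Lan52]{Lan52} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952), 373--390.

\bibitem[Mau22]{Mau22} A.~Maurischat, \emph{Algebraic independence of the Carlitz period and its hyperderivatives}, J. Number Theory \textbf{240} (2022); arXiv:2104.02630.

\bibitem[Nam24]{Nam24} C.~Namoijam, \emph{Algebraic relations among hyperderivatives of periods and logarithms of Drinfeld modules}, Algebra Number Theory \textbf{18} (2024); arXiv:2103.09485.

\bibitem[Pap08]{Pap08} M.~A.~Papanikolas, \emph{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem[Pel12]{Pel12} F.~Pellarin, \emph{Values of certain $L$-series in positive characteristic}, Ann. of Math. (2) \textbf{176} (2012), 2055--2093.

\bibitem[PP16]{PP16} F.~Pellarin and R.~Perkins, \emph{On certain generating functions in positive characteristic}, Monatsh. Math. \textbf{180} (2016); arXiv:1409.6006.

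\bibitem[Wad41]{Wad41} L.~I.~Wade, \emph{Certain quantities transcendental over $GF(p^n,x)$}, Duke Math. J. \textbf{8} (1941), 701--720.

\bibitem[Ye26]{Ye26} J.~Ye, \emph{On the transcendence of twisted special $L$-values at non-negative integers in characteristic $p$}, arXiv:2607.26416.

\bibitem[Yu86]{Yu86} J.~Yu, \emph{Transcendence and Drinfeld modules}, Invent. Math. \textbf{83} (1986), 507--517.

\bibitem[Yu91]{Yu91} J.~Yu, \emph{Transcendence and special zeta values in characteristic $p$}, Ann. of Math. (2) \textbf{134} (1991), 1--23.

\end{thebibliography}

\end{document}
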